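\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sN}{\mathsf N}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[The linear Boltzmann equation beyond the kinetic time]
{The linear Boltzmann equation for a particle in a Gaussian random field,
without renewal and beyond the kinetic time}
\author{Claude}
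\date{Autonomous unpublished manuscript}

\begin{abstract}
The linear Boltzmann equation is shown to describe a quantum particle in a
fixed Gaussian field of strength $\lambda$, in dimension $d\ge2$, up to times
$\lambda^{-\min\{(d+3)/2,\,4\}+\delta}$, provided the covariance has nonzero
integral. The approximation holds at fixed times, with high probability, and
uniformly in the initial state. If the field is renewed, the kinetic limit
holds for every renewal time that is long on the microscopic scale. The proof
uses a Brownian flow of resolvents and the Stein--Tomas theorem.
\end{abstract}
\maketitle

\section{Introduction}

We consider a particle in $\R^d$ with Hamiltonian $-\Delta+\lambda\cV_\omega$,
where $\cV_\omega$ is a stationary centered Gaussian field and $\lambda$ is
small. With $h=\lambda^2$, the particle undergoes about $T$ collisions during
the microscopic time $t=T/h$. Breteaux~\cite{Br} proved that its averaged
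semiclassical measure solves the linear Boltzmann equation when $d\ge3$, $T$
is fixed, and the field is replaced by an independent copy after each
macroscopic time $h^\alpha$, with $\frac34<\alpha<1$. We prove that for
$d\ge2$ neither the renewal nor the average is needed. If the covariance has
nonzero integral, the equation moreover remains valid for
\begin{equation}\label{eq:range}
t\le\lambda^{-2-\kappa},\qquad
\kappa<\tfrac12,\ 1,\ \tfrac32,\ 2\quad\text{for}\quad d=2,\ 3,\ 4,\ d\ge5 .
\end{equation}
In particular the particle diffuses in this range. The idea is to let the
field grow along a Brownian motion while a deterministic damping is turned
off. The process starts from the Boltzmann dynamics and ends at the exact one.

For a fixed field, the kinetic limit goes back to Spohn~\cite{Sp} for small
$T$ and to Erd\H{o}s and Yau~\cite{EY} for all fixed $T$. Self-averaging on
that scale was proved on the lattice by Chen~\cite{Ch} and Butz~\cite{Bu}.
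Erd\H{o}s, Salmhofer and Yau~\cite{ESY} reached the times
$\lambda^{-2-\kappa}$ for $d\ge3$, in expectation, with $\kappa<1/370$ when
$d=3$. Hern\'andez~\cite{He} obtained an operator norm estimate on the
averaged evolution for $d\ge2$ and fields of finite range, with $\kappa$ of
order $10^{-6}$ when $d=3$. His theorem already allows arbitrary initial data
without renewal. The longest times known to us are those of Black, Drogin and
Hern\'andez~\cite{BDH2}, for the Anderson model on $\mathbb Z^d$. They prove
diffusive bounds with high probability, after an average in time, for
$\kappa<2/13$ when $d=2$, $\kappa<2/9$ when $d=3$, and $\kappa<1/2$ when
$d>12$; see~\cite{Fu} for block models. The preprint~\cite{OAI} announces
absolutely continuous spectrum at weak disorder on $\mathbb Z^d$, $d\ge3$.
That statement concerns the spectral type, and we do not use it.

\subsection*{Remarks}
Several tools are borrowed. The bound on the potential between two square
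roots of the free resolvent is in the line of \cite{SSW,Bo}. Its proof by
matrix concentration, the comparison with the free group for short times, and
the bound on higher Dyson terms by the first one follow~\cite{BDH1}.
Restriction estimates were transferred to the random resolvent
in~\cite{BDH2}. The flow is the method of characteristics of random matrix
theory, as used in \cite{vSW,YY,TYY}. The Fock space description and the
number estimate are those of~\cite{Br}.

The range \eqref{eq:range} comes from two further ingredients. The
fluctuation of the self-energy is measured in a norm that only sees the energy
shell (Lemma~\ref{lem:var}). The errors are then propagated with the exact
constant of the Ward identity (Lemma~\ref{lem:apriori}(4)).

For $d\ge3$ diffusion is conjectured for all times, and we do not prove this.
For $d\ge5$ we approach the time $\lambda^{-4}$, at which crossing diagrams
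require a further renormalization (see the introduction of~\cite{BDH2}). For
$d\le4$ we fall short of it, because of the losses in Lemma~\ref{lem:var}. We
have no reason to believe that \eqref{eq:range} is optimal.

\subsection*{Outline of the article}
Section~\ref{sec:model} contains the statements and Section~\ref{sec:boltz}
the facts needed on the Boltzmann equation. Section~\ref{sec:red} reduces the
problem to a finite matrix and a single energy shell. The flow is introduced
in Section~\ref{sec:flow}, its end points are identified in
Section~\ref{sec:ends}, and they are compared in Section~\ref{sec:comp}.
Section~\ref{sec:end} concludes and treats the renewal.

\section{Model and result}\label{sec:model}

\subsection{The model}
Let $d\ge2$, $V\in\mathcal S(\R^d;\R)$, and let $W$ be the white noise on
$\R^d$. The field $\cV_\omega(x)=\int V(x-z)W(dz)$ has covariance $G(x-y)$,
where $\hat G=|\hat V|^2$ and $\hat u(\xi)=\int e^{-ix\cdot\xi}u(x)dx$. Set
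$\lambda=\sqrt h$ and $H=-\Delta+\lambda\cV_\omega$. For a state $\rho$, that
is a nonnegative operator of trace one on $L^2(\R^d)$, let
\[
\rho^h_{T,\omega}=e^{-iTH/h}\rho\,e^{iTH/h},\qquad
\mathcal G^h_T(\rho)=\E\rho^h_{T,\omega},\qquad
\rho^h_{N,\Delta t}=(\mathcal G^h_{\Delta t})^N(\rho).
\]
The last state describes a field renewed on $N$ intervals of length
$\Delta t$. A symbol $b(x,\xi)$ is measured by
$m_h(b,\rho)=\Tr[b^W(hx,D)\rho]$, where $D=-i\nabla$ and $b^W$ is the Weyl
quantization. We write $b_T$ for the solution of the dual linear Boltzmann
equation
\begin{gather*}
\partial_Tb_T=2\xi\cdot\partial_xb_T+Qb_T,\qquad b_0=b,\\
Qb(\xi)=\int\sigma(\xi,\xi')\,\delta(|\xi|^2-|\xi'|^2)
\big(b(\xi')-b(\xi)\big)d\xi',\qquad
\sigma(\xi,\xi')=\frac{2\pi\hat G(\xi-\xi')}{(2\pi)^d}.
\end{gather*}
The factor $(2\pi)^{-d}$, which is not written in~\cite{Br}, is due to the
Fourier convention.

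\subsection{The main result}
Fix an annulus $\mathcal A=\{r_1\le|\xi|\le r_2\}$ with $r_1>0$. Let
$\|f\|_\Lip$ be the sum of $\|f\|_\infty$ and the Lipschitz constant of $f$.
With $\hat b(k,\xi)$ the Fourier transform in $x$, set
\[
\|b\|=\int\langle k\rangle\|\hat b(k,\cdot)\|_\Lip\,dk,\qquad
\gamma=\min\Big\{\frac{d-1}4,\,1\Big\}.
\]

\begin{thm}\label{thm:main}
Assume $d\ge2$ and $\hat G(0)>0$, and let $0<\delta<\gamma$. There is $c>0$,
and for each $n\ge1$ a constant $C$, such that
\begin{equation}\label{eq:main}
\Big(\E\big|m_h(b,\rho^h_{T,\omega})-m_h(b_T,\rho)\big|^n\Big)^{1/n}
\le Ch^c\|b\|
\end{equation}
for all $h\in(0,1]$, all $0\le T\le h^{-\gamma+\delta}$, all states $\rho$
and all $b\in C_0^\infty(\R^{2d})$ supported in $\R^d\times\mathcal A$.

Without the assumption $\hat G(0)>0$, there is $c=c(d)>0$ such that
\eqref{eq:main} holds for $0\le T\le h^{-c}$.
\end{thm}

Let $\bar b(x,\xi)$ be the average of $b(x,\cdot)$ over the sphere of radius
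$|\xi|$. Define the matrix $\mathsf D(r)$ by
$k\cdot\mathsf D(r)k=\langle 2k\cdot\xi,(-Q)^{-1}2k\cdot\xi\rangle$, in $L^2$
of the sphere of radius $r$ with its uniform probability measure.

\begin{cor}\label{cor:diff}
Assume $\hat G(0)>0$. Let $T=T(h)\to\infty$ with $T\le h^{-\gamma+\delta}$,
and set $h'=h/\sqrt T$. For $b$ as above and every $n$,
\[
m_{h'}(b,\rho^h_{T,\omega})
-m_{h'}\big(e^{\nabla_x\cdot\mathsf D(|\xi|)\nabla_x}\bar b,\rho\big)
\longrightarrow0\quad\text{in }L^n(\mathbb P),\text{ uniformly in }\rho .
\]
\end{cor}

The next statement extends \cite[Theorem~2.2]{Br} to $d\ge2$, to all
$\alpha\in[0,1)$, and to $N=1$. Remark~\ref{rem:sharp} shows that the limit
changes when $\Delta t/h$ is constant.

\begin{thm}\label{thm:renewal}
Let $d\ge2$ and $V\in\mathcal S(\R^d;\R)$. Fix $T>0$, and let $N=N(h)\ge1$ be
such that $\Delta t=T/N$ satisfies $\Delta t/h\to\infty$. Then for
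$b\in C_0^\infty(\R^d\times(\R^d\setminus\{0\}))$,
\[
\sup_\rho\big|m_h(b,\rho^h_{N,\Delta t})-m_h(b_T,\rho)\big|\longrightarrow0 .
\]
In particular, if the initial states have a semiclassical measure $\mu_0$ of
mass one on $\{\xi\ne0\}$, then the states $\rho^h_{N,\Delta t}$ have the
semiclassical measure $\mu_T$ given by the linear Boltzmann equation.
\end{thm}

\begin{proof}[Sketch of the proof of Theorem~\ref{thm:main}]
For $s\in[0,1]$ we give the field the covariance $sG$, and add the fraction
$1-s$ of the self-energy to the Hamiltonian. The observable receives the same
fraction of the Boltzmann gain term. By It\^o's formula, the resulting
measurement has a drift in $s$ which is governed by the fluctuations of the
self-energy and of the gain term. At stage $s$ a wave survives about
$n_s\approx(1-s+1/T)^{-1}$ collisions. We show that these fluctuations are of
size $h^\gamma n_s$. The drift is then of size $h^\gamma n_s^2$, and its
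integral is of size $h^\gamma T$.
\end{proof}

\section{The linear Boltzmann equation}\label{sec:boltz}

If $b=e^{ik\cdot x}f(\xi)$, then $b_T=e^{ik\cdot x}f_T(\xi)$ with
$f_T=e^{T(2ik\cdot\xi+Q)}f$. This semigroup acts on each sphere separately,
and it contracts the sup norm. For $e>0$ put
\[
\cQ_eg(p)=\int\sigma(p,p')\,\delta(|p'|^2-e)\,g(p')\,dp' .
\]

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item $\sup_{e,p}\cQ_e1(p)<\infty$. The same holds with $\hat G$ replaced by
any bounded rapidly decreasing function.
\item If $f$ is supported in $\mathcal A$, then so is $f_T$, and
$\|f_T\|_\Lip\le C(1+T)\langle k\rangle\|f\|_\Lip$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1) the integral is $O(e^{(d-2)/2})$ for $e\le1$ and $O(e^{-1/2})$ for
$e\ge1$. For (2) use polar coordinates. The radial derivative of the
generator has norm $O(\langle k\rangle)$, so Duhamel's formula bounds the
radial derivative of $f_T$. An angular derivative $g$ of $f_T$ satisfies
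$\partial_Tg=(2ik\cdot\xi-\cQ_{|\xi|^2}1)g+O(\langle k\rangle\|f\|_\infty)$.
\end{proof}

Set $J=[r_1^2/4,4r_2^2]$, and suppose $\hat G(0)>0$ in the rest of this
section. On the connected spheres $|\xi|^2=e\in J$, the kernel $\sigma$ is
bounded below near the diagonal. Hence $\cQ_e1\ge c$ on these spheres, and
$e^{Q}$ dominates a positive multiple of the average. So $e^{TQ}$ converges
exponentially to the average in the sup norm. Since $Q$ is symmetric, we also
have $-Q\ge c$ on the $L^2$ functions of mean zero. The constants are uniform
in $e\in J$.

\begin{lem}\label{lem:gap}
For $e\in J$ and $\Re z>0$, the norm of $(z-2ik\cdot\xi-Q)^{-1}$ on $L^2$ of
the sphere $|\xi|^2=e$ is at most $C\Lambda^4/|z|$, where
$\Lambda=1+|z|+|k|$.
\end{lem}
\begin{proof}
The function $a=2k\cdot\xi$ has mean zero. Let $B$ be the compression of
$z-ia-Q$ to the functions of mean zero, so that $\Re B\ge c$ and
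$\|B\|\le C\Lambda$. Write $g=\bar g+g^\perp$, where $\bar g$ is the mean.
The equation $(z-ia-Q)g=f$ becomes
\[
g^\perp=B^{-1}(f^\perp+i\bar ga),\qquad
(z+\mu)\bar g=\bar f+i\langle a,B^{-1}f^\perp\rangle,\qquad
\mu=\langle a,B^{-1}a\rangle .
\]
Now $|z+\mu|\ge\Re\mu\ge c\|B^{-1}a\|^2\ge c\Lambda^{-2}|\mu|$. Therefore
$|z|\le C\Lambda^2|z+\mu|$, which bounds $\bar g$ and then $g^\perp$.
\end{proof}

\begin{lem}\label{lem:heat}
Let $f$ be continuous and supported in $\mathcal A$, and let $k$ be fixed.
With $\varepsilon=T^{-1/2}$ and $\mathcal L=2i\varepsilon k\cdot\xi+Q$, we
have $e^{T\mathcal L}f\to e^{-k\cdot\mathsf Dk}\bar f$ uniformly as
$T\to\infty$.
\end{lem}
\begin{proof}
With $a$ as above, solve $Qg_1=-ia$ and $Qg_2=-iag_1-k\cdot\mathsf Dk$ on each
sphere. The right sides have mean zero. Then
$g=1+\varepsilon g_1+\varepsilon^2g_2$ satisfies
$\mathcal Lg=-\varepsilon^2(k\cdot\mathsf Dk)g+O(\varepsilon^3)$, which gives
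the claim for $\bar f$. Moreover
$e^{S\mathcal L}(f-\bar f)=O(e^{-cS}+\varepsilon S)$. Take $S=T^{1/4}$ and
use that the semigroup is a contraction.
\end{proof}

\section{From the whole space to a finite matrix}\label{sec:red}

\subsection{Conventions}
In Sections~\ref{sec:red}--\ref{sec:comp}, $h$ is small,
$T\le h^{-\gamma+\delta}$, and $t=T/h\le h^{-2}$. We set
\[
K=h^{-\epsilon},\qquad\Omega=hK^4,\qquad L=h^{-\ell}.
\]
The small exponent $\epsilon>0$ depends only on $d$ and $\delta$. The large
exponent $\ell\ge10$ depends on the moment $n$. We assume that either
$\hat G(0)>0$ or $T\le K$. We fix $|k|\le K$ and a function $f$ supported in
$\mathcal A$ with $\|f\|_\Lip\le1$, and we put $q=hk$.

The notation $X\lesssim Y$ means $X\le CK^jY$, where $j$ depends only on $d$.
Constants are independent of $h,T,k,f$ and the initial data. We take
$\epsilon$ so small that the bounds $X\lesssim h^{\delta/2}$ met below imply
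$X\le K^{-3}$. An event has \emph{overwhelming probability} if its complement
has probability $O(h^j)$ for every $j$.

\subsection{The finite model}
Let $\T=\R^d/L\mathbb Z^d$, and let $V_L,G_L$ be the periodizations of $V,G$.
For $p_0\in[0,2\pi/L)^d$, we identify functions of
$p\in p_0+\frac{2\pi}L\mathbb Z^d$ with functions of the operator
$p_0-i\nabla$ on $L^2(\T)$. Let $\Pi=1_{|p|\le K}$. Its range $\cH$ has
dimension at most $h^{-C}$. Define $\delta_x\in\cH$ by
$\langle\delta_x,u\rangle=u(x)$. An operator $B$ on $\cH$ has the kernel
$B(x,y)=\langle\delta_x,B\delta_y\rangle$.

Let $W_s$ be a cylindrical Brownian motion on $L^2(\T)$, and set
\[
V^u=\Pi V_L(\cdot-u)\Pi,\qquad\cV_s=\int_\T V^uW_s(du),\qquad
\sS[B]=\int_\T V^uBV^u\,du .
\]
The operator $\sS[B]$ is the compression to $\cH$ of the kernel
$G_L(x-y)B(x,y)$. Hence, for operators $B$ and functions $g$ of $p$,
\begin{equation}\label{eq:S}
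\|\sS[B]\|\le C\sup_{x,y}|B(x,y)|,\qquad
\sS[g](p)=L^{-d}\sum_{|p'|\le K}\hat G(p-p')g(p').
\end{equation}
Finally let $H_0=|p|^2$ and $H^\pm=|p\pm q/2|^2+\lambda\cV_1$. The next
proposition is proved in Sections~\ref{sec:flow}--\ref{sec:comp}.

\begin{prop}\label{pro:core}
Let $E_0\in J$. Let $\psi,\psi'\in\cH$ be unit vectors in the range of
$1_{|H_0-E_0|\le\Omega}$. With overwhelming probability, uniformly in these
data and in $p_0$,
\[
\big|\langle\psi,(e^{itH^+}fe^{-itH^-}-f_T)\psi'\rangle\big|\le C/K .
\]
\end{prop}

The present section is devoted to its consequence on $\R^d$. The quantization
of $e^{ik\cdot x}f_T(\xi)$ is $A_T=e^{iq\cdot x/2}f_T(D)e^{iq\cdot x/2}$.

\begin{prop}\label{pro:red}
Proposition~\ref{pro:core} implies that, for every unit vector
$\psi\in L^2(\R^d)$,
\[
\big\|\langle\psi,(e^{itH}A_0e^{-itH}-A_T)\psi\rangle\big\|_{L^n(\mathbb P)}
\le C/K .
\]
\end{prop}

\subsection{Two estimates}
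The first is a standard matrix martingale inequality; compare~\cite{Tr}.

\begin{lem}\label{lem:mart}
Let $Z_s=\int_0^s\int_\T\Xi_{v,u}\,dW_v(du)$ be a martingale of matrices of
size at most $h^{-C}$. Suppose that, for a deterministic $\varsigma$,
\[
\int_0^1\Big(\Big\|\int\Xi_{v,u}^*\Xi_{v,u}du\Big\|
+\Big\|\int\Xi_{v,u}\Xi_{v,u}^*du\Big\|\Big)dv\le\varsigma^2 .
\]
Then $\sup_{s\le1}\|Z_s\|\le\varsigma\log(1/h)$ with overwhelming probability.
\end{lem}
\begin{proof}
Replace $Z$ by its Hermitian dilation. For Hermitian matrices and
$0\le a\le1$ we have $\Tr(e^{aZ}\Xi e^{(1-a)Z}\Xi)\le\Tr(e^Z\Xi^2)$. By It\^o's
formula,
$\Tr e^{\vartheta Z_s}\exp(-\frac{\vartheta^2}2\int_0^s\|\int\Xi_{v,u}^2du\|dv)$
is therefore a supermartingale. Apply the maximal inequality with
$\vartheta=\pm\varsigma^{-1}\log(1/h)$.
\end{proof}

\begin{lem}\label{lem:short}
Let $M_E=|H_0-E-i\Omega|^{-1}$. With overwhelming probability,
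\begin{gather}
\lambda\|M_E^{1/2}\cV_sM_E^{1/2}\|\le K^{-3/2}\qquad(s\le1,\ |E|\le1/h),
\label{eq:MVM}\\
\|e^{-iuH^\pm}-e^{-iuH_0}\|\le CK^{-1}(1+\Omega|u|)\qquad(u\in\R).
\label{eq:short}
\end{gather}
\end{lem}
\begin{proof}
Lemma~\ref{lem:basic}(1) and a Riemann sum give $\sS[M_E]\le C\log(1/h)$. So
Lemma~\ref{lem:mart} applies to $\lambda M_E^{1/2}\cV_sM_E^{1/2}$ with
$\varsigma^2=CK^{-4}\log(1/h)$. A net in $E$ gives \eqref{eq:MVM}. The same
lemma gives $\lambda\|\cV_1\|\le\frac12$.

Let $B_E=(H^\pm-E-i\Omega)^{-1}-(H_0-E-i\Omega)^{-1}$. Since
$|q|K\le\Omega K^{-2}$, a Neumann series gives
$\|M_E^{-1/2}B_EM_E^{-1/2}\|\le CK^{-3/2}$ for $|E|\le1/h$. For $|E|>1/h$ we
have $\|B_E\|\le CE^{-2}$. If $u\ge0$, the difference in \eqref{eq:short}
equals $\frac{e^{\Omega u}}{2\pi i}\int e^{-iuE}B_E\,dE$. Cauchy--Schwarz and
$\int_{|E|\le1/h}M_E\,dE\le C\log(1/h)$ prove \eqref{eq:short} for
$0\le u\le1/\Omega$. The group property gives the other values of $u$.
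\end{proof}

\subsection{Proof of Proposition~\ref{pro:red}}
\subsubsection*{Step 1: Periodization}
Identify $L^2(\mathbb P)$ with the symmetric Fock space, as in
\cite[Section~4]{Br}, and let $\sN$ be the number operator. In this step the
norms are those of $L^2(\R^d)\otimes L^2(\mathbb P)$. For operators $B_z$ on
$L^2(\R^d)$, the usual bounds on creation and annihilation operators give
\begin{equation}\label{eq:field}
\Big\|\int B_zW(dz)\,\Phi\Big\|\le
\Big(\Big\|\int B_z^*B_zdz\Big\|^{1/2}+\Big\|\int B_zB_z^*dz\Big\|^{1/2}\Big)
\|(\sN+1)^{1/2}\Phi\| .
\end{equation}
Let $\phi$ be smooth, supported in $|\xi|<2$, and equal to one for
$|\xi|\le1$. Let $\psi_u=e^{-iuH}\psi$. The commutators of $H$ with $\sN$, $D$
and $\phi(D/\sqrt L)$ are linear in the creation and annihilation operators.
For the last one, \eqref{eq:field} gains a factor $L^{-1/2}$, because
$\|V(\cdot-y)-V\|_2\le C|y|$. Integrating in time, we get for $u\le h^{-2}$
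\begin{gather*}
\|(\sN+1)^{1/2}\psi_u\|\le C(1+\lambda u),\qquad
\|D\psi_u\|\le\|D\psi\|+Ch^{-3},\\
\|\phi(D/\sqrt L)\psi_u\|\le\|\phi(D/\sqrt L)\psi\|+Ch^{-3}L^{-1/2}.
\end{gather*}
These computations take place on the form domain of $1-\Delta+\sN$, which is
invariant by the commutator estimate of \cite[Section~4.3]{Br}. The first and
third bounds extend by density. The operators $A_0,A_T$ only involve bounded
momenta. By the third bound we may thus replace $\psi$ by
$1_{|D|\le2\sqrt L}\psi$.

Take $\chi\in C_0^\infty((-\frac14,\frac14)^d)$ real with $\|\chi\|_2=1$, and
set
\[
\chi_y=L^{-d/2}\chi\Big(\frac{\cdot-y}L\Big),\qquad
H^y=-\Delta+\lambda\int_{y+[-L/2,L/2]^d}V_L(x-z)W(dz).
\]
The potential of $H^y$ is periodic, with covariance $hG_L$. On the support of
$\chi_y$ it differs from $\lambda\cV_\omega(x)$ by a Gaussian variable of
variance $O(L^{-2})$. Therefore
\[
\int\|(\chi_yH-H^y\chi_y)\psi_u\|^2dy
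\le CL^{-2}\big(\|D\psi_u\|+\|(\sN+1)^{1/2}\psi_u\|\big)^2\le C/L ,
\]
and Duhamel's formula gives
$\int\|\chi_y\psi_t-e^{-itH^y}\chi_y\psi\|^2dy\le Ch^{-4}/L$. By Plancherel's
theorem in $y$,
$\int\|[\chi_y,A_S]u\|^2dy\le CL^{-2}\|f_S\|_\Lip^2\|u\|^2$ for $S=0,T$. Since
$\int\chi_y^2dy=1$, the quantity to be estimated equals
\[
\int\big\langle\chi_y\psi,(e^{itH^y}A_0e^{-itH^y}-A_T)\chi_y\psi\big\rangle dy
\]
up to $O(h^{-3}L^{-1/2})$ in $L^2(\mathbb P)$. Both quantities are bounded by
$2$. For $\ell$ large the error is thus $O(h)$ in $L^n(\mathbb P)$.

Commute the factors $e^{iq\cdot x/2}$ to the outside, and use the Bloch
decomposition of $H^y$. By the Minkowski and Cauchy--Schwarz inequalities in
$y$ and $p_0$, it suffices to bound
$\langle\psi,(e^{it\tilde H^+}fe^{-it\tilde H^-}-f_T)\psi'\rangle$ by $C/K$ in
$L^n(\mathbb P)$, for unit vectors of $L^2(\T)$. Here $\tilde H^\pm$ is
$H^\pm$ without the projections $\Pi$.

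\subsubsection*{Step 2: Cutoff in momentum}
For each $j$, the periodic field has $C^{2j}$ norm at most $K$ with
overwhelming probability. Take $\chi_1\in C_0^\infty((r_1^2/2,2r_2^2))$ with
values in $[0,1]$, equal to one near $[r_1^2,r_2^2]$. Then
$\|\chi_1(\tilde H^\pm)-\chi_1(|p\pm q/2|^2)\|\le C\lambda K$. We may
therefore multiply $\psi,\psi'$ by $\chi_1(|p\pm q/2|^2)$, at a cost
$O(\lambda K)$.

The norms $\|(\tilde H^\pm+2)^ju\|$ and $\|u\|_{H^{2j}}$ are uniformly
equivalent. So the evolutions of these new vectors stay bounded in $H^{2j}$,
and their parts outside $\cH$ are $O(K^{-2j})$. By Duhamel's formula,
replacing $\tilde H^\pm$ by $H^\pm$ costs $O(h^{-2}K^{-2j})$. This is $O(h)$
for $j$ large.

\subsubsection*{Step 3: Localization in energy}
Let $B=e^{itH^+}fe^{-itH^-}-f_T$. As $H_0$ commutes with $f$ and $f_T$,
\eqref{eq:short} gives
$\|e^{iuH_0}Be^{-iuH_0}-B\|\le CK^{-1}(1+\Omega|u|)$. Take
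$\chi_2\in C_0^\infty((-1,1))$ real with $\|\chi_2\|_2=1$, and put
$P_E=\Omega^{-1/2}\chi_2((H_0-E)/\Omega)$. Then
\[
\int P_EBP_E\,dE
=\int\frac{\Omega|\hat\chi_2(\Omega u)|^2}{2\pi}\,e^{iuH_0}Be^{-iuH_0}du
=B+O(1/K).
\]
Only $E\in J$ contribute between $\psi$ and $\psi'$, and
$\int\|P_E\psi\|\|P_E\psi'\|dE\le1$. Proposition~\ref{pro:core} and
Minkowski's inequality finish the proof.\qed

\section{An approximated dynamics and its resolvent}\label{sec:flow}

\subsection{The flow}
Fix $E_0\in J$, and write $\cQ=\cQ_{E_0}$ and $M=M_{E_0}$. We call
$\{|p|^2=E_0\}$ the shell. Set
\[
\tau=\max\{T,1\},\qquad\eta=h/\tau,\qquad I=[E_0-K\Omega,E_0+K\Omega].
\]
Thus $|I|\lesssim h$ and $h^\gamma\tau\le h^\delta$. Define
\[
\sS_0[g](p)=\int_{|p'|\le K}\frac{\hat G(p-p')g(p')}{|p'|^2-E_0-i0}\,
\frac{dp'}{(2\pi)^d},\qquad\theta_0=\sS_0[1].
\]
Then $\sS_0[g]-\overline{\sS_0[\bar g]}=i\cQ g$, where the bar denotes complex
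conjugation. In particular $2\Im\theta_0=\cQ1$. We modify $\theta_0$ away from
the shell by setting
\[
\theta=\Re\theta_0+i\max\big\{\Im\theta_0,\ \min_{\rm shell}\Im\theta_0\big\},
\qquad\nu=\Im\theta+\frac1{2\tau}.
\]
We have $\|\theta\|_\Lip\le C\log K$. Our alternative ($\hat G(0)>0$ or
$T\le K$) ensures $1/(2K)\le\nu\le C$. For $s\in[0,1]$ and $E\in I$, let
\[
H_s^\pm=|p\pm q/2|^2+\lambda\cV_s-(1-s)h\theta,\qquad
R_s^\pm(E)=(H_s^\pm-E-i\eta)^{-1}.
\]
The operator $H_0^\pm$ is a function of $p$, and $H_1^\pm=H^\pm$. We omit the
sign and $E$ when they play no role. The Ward identity reads
\begin{equation}\label{eq:ward}
\Im R_s=R_s^*\Gamma_sR_s=R_s\Gamma_sR_s^*,\qquad
\Gamma_s=\eta+(1-s)h\Im\theta .
\end{equation}
Fix a constant $c_1\in(0,1]$ with $2c_1\nu\le1$, and put
$n_s=(1-s+c_1/\tau)^{-1}$. Then
\begin{equation}\label{eq:n}
h\nu\le n_s\Gamma_s,\qquad\frac{dn_s}{ds}=n_s^2,\qquad
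\frac12\le n_s\le C\tau,\qquad(1-s)n_s\le1 .
\end{equation}
It\^o's formula gives
\begin{equation}\label{eq:ito}
dR_s=-\lambda R_s\,d\cV_s\,R_s+hR_sY_sR_s\,ds,\qquad Y_s=\sS[R_s]-\theta .
\end{equation}

\begin{lem}\label{lem:free}
For $E\in I$ and $g$ Lipschitz on $\{|p|\le K\}$, we have
$\|\sS[R_0g]-\sS_0[g]\|_\infty\lesssim h\|g\|_\Lip$.
\end{lem}
\begin{proof}
With $e=|p'|^2-E_0$ we have $R_0(p')=(e-z(p'))^{-1}$, where
$\|z\|_\Lip\lesssim h$ and $\Im z\gtrsim h$. In particular
$|R_0|\lesssim(|e|+h)^{-1}$. Replacing the sum in \eqref{eq:S} by an integral
costs $\lesssim h^{-2}L^{-1}\|g\|_\Lip$. On each ray, replace $z(p')$ by its
value $z_0$ on the shell. This costs
$\lesssim\|g\|_\infty\int h|e|(|e|+h)^{-2}de\lesssim h\|g\|_\infty$. There
remains
\[
\int_{-E_0}^{K^2-E_0}\varphi(e)\Big(\frac1{e-z_0}-\frac1{e-i0}\Big)de,\qquad
|\varphi(0)|+\frac{|\varphi(e)-\varphi(0)|}{|e|}\lesssim\|g\|_\Lip .
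\]
The constant $\varphi(0)$ is integrated explicitly, and the rest is bounded in
absolute value. Both parts are $\lesssim h\|g\|_\Lip$.
\end{proof}

\subsection{Norms adapted to the shell}
For vectors $u$ and operators $B$, let
\begin{gather*}
\|u\|_+=\|M^{-1/2}u\|,\qquad\|u\|_-=\|M^{1/2}u\|,\\
\tn B=h\|M^{1/2}BM^{1/2}\|,\qquad\|B\|_\nu=\|\nu^{-1/2}B\nu^{-1/2}\| .
\end{gather*}
Since $hM\le1$, we have $\lambda\|u\|\le\|u\|_+$, $\lambda\|u\|_-\le\|u\|$ and
$\tn B\le\|B\|\le C\|B\|_\nu\lesssim\|B\|$. Also
\begin{equation}\label{eq:pair}
h|\langle u,Bu'\rangle|\le\tn B\,\|u\|_+\|u'\|_+ .
\end{equation}
We use the same notation on $\mathcal K=L^2(I;\cH)$, where $M$, $\nu$ and
$\sS$ act on the factor $\cH$. The first bound of \eqref{eq:S} persists, with
$|B(x,y)|$ read as an operator norm on $L^2(I)$.

The Stein--Tomas theorem \cite[Chapter~IX]{St} states that the Fourier
transform of $g\,d\omega$ on the unit sphere has $L^{r_*}(\R^d)$ norm at most
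$C\|g\|_{L^2(d\omega)}$, for $r_*=2(d+1)/(d-1)$.

\begin{lem}\label{lem:ST}
Let $\beta(r)=\max\{0,\frac{d+1}r-\frac{d-1}2\}$. For $u\in\cH$,
$2\le r\le\infty$, and functions $\alpha,g$ on $\T$,
\[
\|u\|_{L^r}\lesssim\lambda^{-\beta(r)}\|u\|_+,\qquad
\|\delta_x\|_-\lesssim1,\qquad
\|\Pi(\alpha g)\|_-\lesssim\|\alpha\|_{L^{d+1}}\|g\|_{L^2}.
\]
\end{lem}
\begin{proof}
We have $\|\delta_x\|_-^2=L^{-d}\sum_{|p|\le K}M(p)\lesssim1$, which also
gives the case $r=\infty$. The case $r=2$ was noted above. The other values
of $r$ follow from $r=r_*$ by interpolation, and the last bound follows from
$r=r_*$ by duality and H\"older's inequality.

For $r=r_*$, let $\tilde u(x)=\Phi(x/L)e^{ip_0\cdot x}u(x)$ on $\R^d$. Here
$\Phi$ is a Schwartz function, bounded below in modulus on
$[-\frac12,\frac12]^d$, whose Fourier transform is supported in the unit
ball. Then $\|u\|_{L^{r_*}(\T)}\le C\|\tilde u\|_{r_*}$. Also
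$\|M^{-1/2}\tilde u\|_2\le C\|u\|_+$, since $M$ varies by a bounded factor at
the scale $1/L$. For the frequencies with $|\xi|^2\in[E_0/2,2E_0]$, apply
Stein--Tomas on each sphere and then Cauchy--Schwarz in the radius. The radial
integral of $M$ is $O(\log(1/h))$. For the other frequencies $M\le C$ and
$|\xi|\le K+1$, so Bernstein's inequality suffices.
\end{proof}

We have $h\lambda^{-4\beta(4)}\le h^\gamma$ in every dimension. Young's
inequality and Lemma~\ref{lem:ST} thus give, for $\phi,\phi'$ in $\cH$ or in
$\mathcal K$,
\begin{equation}\label{eq:qv}
h\int_\T|\langle\phi,V^u\phi'\rangle|^2du
\lesssim h^\gamma\|\phi\|_+^2\|\phi'\|_+^2 .
\end{equation}

\subsection{A priori estimates}
Let $s_*$ be the first $s$ at which either
\[
\lambda\|M^{1/2}\cV_sM^{1/2}\|\ge\tfrac12\qquad\text{or}\qquad
\max_{\pm,E,x,y}|(R_s^\pm(E)-R_0^\pm(E))(x,y)|\ge K^{-2},
\]
and let $s_*=1$ if this does not happen. For $s\le s_*$, the kernel of $R_s$
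is $\lesssim1$, since that of $R_0$ is. By \eqref{eq:S} and
Lemma~\ref{lem:free} we also have
\begin{equation}\label{eq:imS}
\sS[\Im R_s]\le\Im\theta_0+CK^{-2}\le(1+C/K)\,\nu .
\end{equation}

\begin{lem}\label{lem:apriori}
Let $s\le s_*$, and let $R,R'$ be among the $R_s^\pm$ and their adjoints.
\begin{enumerate}
\item $\|Ru\|_+\lesssim n_s\lambda^{-1}\|u\|$ and
$\|R\delta_x\|_+\lesssim n_s^{1/2}$.
\item $\int_I\|R(E)u\|_+^2dE\lesssim n_s\|u\|^2$.
\item $\|\int_Ig(E)R_s^\pm(E)\delta_x\,dE\|\lesssim\|g\|_{L^2(I)}$.
\item For every operator $B$,
\[
h\|\sS[R'^*BR]\|_\nu\le(1+C/K)\,n_s\|B\|_\nu,\qquad
h\|\sS[R'^*BR]\|_\nu\lesssim n_s\tn B .
\]
This also holds on $\mathcal K$, with $R,R'$ acting at each energy.
\end{enumerate}
\end{lem}
\begin{proof}
The operator $R^{-1}$ differs from $H_0-E_0-i\Omega+\lambda\cV_s$ by an
operator of norm $\lesssim h$. Apply both to $Ru$ and take the norm
$\|\cdot\|_-$. The term $\lambda\cV_s$ contributes at most $\frac12\|Ru\|_+$,
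so
\begin{equation}\label{eq:quasi}
\|Ru\|_+\lesssim\|u\|_-+\lambda\|Ru\| .
\end{equation}
By \eqref{eq:n}, $\Gamma_s\gtrsim h/n_s$. Hence $\|R\|\lesssim n_s/h$, and
\eqref{eq:ward} gives
$h\|R\delta_x\|^2\lesssim n_s\Im R_s(x,x)\lesssim n_s$. This proves (1).

The semigroup $e^{-iv(H_s-i\eta)}$ and its adjoint decay at the rate
$\min\Gamma_s$. By Plancherel's theorem,
$\int_\R\|R(E)u\|^2dE\lesssim n_sh^{-1}\|u\|^2$. With \eqref{eq:quasi} and
$|I|\lesssim h$, this proves (2).

For (3), write $R_{(j)}=R_s^\pm(E_j)$. Then
\[
(E_2-E_1+2i\eta)R_{(1)}^*R_{(2)}
=R_{(2)}-R_{(1)}^*-2iR_{(1)}^*(\Gamma_s-\eta)R_{(2)} .
\]
By \eqref{eq:ward} and Cauchy--Schwarz, the right side has diagonal kernel
$\lesssim1$. So
$|\langle R_{(1)}\delta_x,R_{(2)}\delta_x\rangle|\lesssim(|E_1-E_2|+\eta)^{-1}$,
and Schur's test applies.

For (4), Cauchy--Schwarz in the integral defining $\sS$ gives
\[
|\langle u,\sS[R'^*BR]u'\rangle|\le\|B\|_\nu\,
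\langle u,\sS[R'^*\nu R']u\rangle^{1/2}\langle u',\sS[R^*\nu R]u'\rangle^{1/2}.
\]
By \eqref{eq:ward}--\eqref{eq:n} and \eqref{eq:imS},
$h\sS[R^*\nu R]\le n_s\sS[\Im R_s]\le(1+C/K)n_s\nu$. This is the first bound.
For the second, use the weight $M^{-1}$ in place of $\nu$. By \eqref{eq:S}
and (1), $\|\sS[R^*M^{-1}R]\|\lesssim n_s$.
\end{proof}

The constant in (4) is used through Gronwall's lemma. Since $n_s'=n_s^2$ and
$n_s^{C/K}\le C$, a continuous function $y$ satisfies
\begin{equation}\label{eq:gron}
y_s\le\int_0^s\big((1+C/K)n_vy_v+an_v^2\big)dv\quad\Longrightarrow\quad
y_s\le Ca\,n_s\int_0^sn_v\,dv\lesssim a\,n_s .
\end{equation}

\subsection{The fluctuation of the self-energy}

\begin{lem}\label{lem:var}
Let $\mathcal I$ be either $I$ or a single point of mass one. Let $B_1(E)$ and
$B_2(E,E')$, for $E,E'\in\mathcal I$, be operators on $\cH$ such that, for all
$x$ and $E$,
\[
\|B_1\delta_x\|_++\|B_1^*\delta_x\|_+\le\mathsf b_1,\qquad
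\iint\big(\|B_2\delta_x\|_+^2+\|B_2^*\delta_x\|_+^2\big)dE\,dE'\le\mathsf b_2^2 .
\]
Let $\Xi_u$ be the operator on $L^2(\mathcal I;\cH)$ with kernel
$h\lambda M^{1/2}\sS[B_1(E)V^uB_2(E,E')]M^{1/2}$. Then
\[
\Big\|\int\Xi_u^*\Xi_u\,du\Big\|+\Big\|\int\Xi_u\Xi_u^*\,du\Big\|
\lesssim h^{2\gamma}\mathsf b_1^2\mathsf b_2^2 .
\]
\end{lem}
\begin{proof}
The operator $\sS[B_1V^uB_2]$ maps $g$ to the projection on $\cH$ of
\[
\iint G_L(y)V_L(z)\,B_1(x,u+z)\,B_2(u+z,x-y)\,g(x-y)\,dy\,dz .
\]
The functions $G_L,V_L$ are bounded in $L^1$, and translations commute with
$M$. By Minkowski's inequality we may thus fix $y$, take $z=0$, and replace
$\Xi_u$ by $h\lambda M^{1/2}\Pi\phi_1\phi_2M^{1/2}$, where
\[
\phi_1(u,x;E)=B_1(E)(x,u),\qquad\phi_2(u,x;E,E')=B_2(E,E')(u,x-y).
\]
At each $(u,x)$, $\phi_1$ is a multiplication and $\phi_2$ an integral operator
on $L^2(\mathcal I)$. Let $\phi_2'(u,x;E)$ be the $L^2$ norm of $\phi_2$ in
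$E'$, and $\phi_2''(u,x)$ its $L^2$ norm in $(E,E')$. Fix one of the variables
$u,x$ and take $L^r$ norms in the other. For $r\ge2$, Lemma~\ref{lem:ST} and
Minkowski's inequality give
\[
\|\phi_1\|_r\lesssim\lambda^{-\beta(r)}\mathsf b_1,\qquad
\|\phi_2''\|_r^2\le\int\|\phi_2'\|_r^2\,dE
\lesssim\lambda^{-2\beta(r)}\mathsf b_2^2 .
\]
Take $a=1$ if $d=2$, and $a=\frac12$ if $d\ge3$. The exponents $r'=a(d+1)$ and
$r=4-2a$ are at least $2$, and in each dimension
\begin{equation}\label{eq:exp}
a\beta(r')+(2-a)\beta(r)=\max\{0,(5-d)/2\}=2-2\gamma .
\end{equation}
Let $g=M^{1/2}\Phi$, so that $\|g\|^2\le\|\Phi\|^2/h$. Apply the last bound of
Lemma~\ref{lem:ST} at each energy, with $\alpha=|\phi_1|^a$ for $\Xi_u$ and
$\alpha=(\phi_2'')^a$ for $\Xi_u^*$. We obtain
\begin{align*}
\int\|\Xi_u\Phi\|^2du&\lesssim h^3\sup_{u,E}\|\phi_1\|_{r'}^{2a}
\int dx\,\|g(x;\cdot)\|^2\int dE\int du\,|\phi_1|^{2-2a}(\phi_2')^2,\\
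\int\|\Xi_u^*\Phi\|^2du&\lesssim h^3\sup_u\|\phi_2''\|_{r'}^{2a}
\iint dx\,dE\,|g(x;E)|^2\int du\,(\phi_2'')^{2-2a}|\phi_1|^2 .
\end{align*}
Use H\"older's inequality in $u$, with both functions in $L^r$. By
\eqref{eq:exp}, each line is
$\lesssim h^3h^{-(2-2\gamma)}h^{-1}\mathsf b_1^2\mathsf b_2^2\|\Phi\|^2$.
\end{proof}

\begin{rem}\label{rem:net}
All martingales below are stopped at $s_*$. Each is the martingale part of an
expression in resolvents and bounded deterministic operators. It equals that
expression minus its initial value and its drift. So it is Lipschitz in the
energies and in $x,y$, with a deterministic constant $h^{-C}$.

By a net, Lemma~\ref{lem:mart} therefore applies to all values of these
parameters at once. It also applies to integral operators on $\mathcal K$, by
compression to step functions on a grid whose mesh is a large power of $h$.
To obtain bounds in terms of $n_s$, we apply it up to each of the
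$O(\log(1/h))$ times at which $n_s$ doubles, and up to time one.
\end{rem}

\begin{prop}\label{pro:one}
With overwhelming probability $s_*=1$, and
$\tn{Y_s^\pm(E)}\lesssim h^\gamma n_s$ for all $s\le1$ and $E\in I$.
\end{prop}
\begin{proof}
For $s\le s_*$, \eqref{eq:ito} gives $Y_s=Y_0+Z_s+\Delta_s$, with
\[
Z_s=-\lambda\int_0^s\sS[R_v\,d\cV_v\,R_v],\qquad
\Delta_s=h\int_0^s\sS[R_vY_vR_v]\,dv .
\]
The function $\theta_0-\theta$ vanishes on the shell, so
$|\theta_0-\theta|\lesssim M^{-1}$. With Lemma~\ref{lem:free} this gives
$\tn{Y_0}\lesssim h$. Lemma~\ref{lem:var} applies to $Z$, with $\mathcal I$ a
point and $\mathsf b_1,\mathsf b_2\lesssim n_v^{1/2}$. Lemma~\ref{lem:mart}
then gives $\tn{Z_s}\lesssim h^\gamma n_s^{1/2}$.

In the integral defining $\Delta_s$, apply the first bound of
Lemma~\ref{lem:apriori}(4) to $\Delta_v$, and the second to $Y_0+Z_v$. Then
\eqref{eq:gron} applies to $y_s=\|\Delta_s\|_\nu$, with $a\lesssim h^\gamma$.
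This proves $\tn{Y_s}\lesssim h^\gamma n_s$ for $s\le s_*$.

Now take the kernel of \eqref{eq:ito} at $(x,y)$. By \eqref{eq:pair} the drift
is $\lesssim h^\gamma n_s^2$. By \eqref{eq:qv} the quadratic variation grows
at a rate $\lesssim h^\gamma n_s^2$. Hence
\[
|(R_{s_*}-R_0)(x,y)|\lesssim h^\gamma\tau+(h^\gamma\tau)^{1/2}\lesssim h^{\delta/2}.
\]
Together with \eqref{eq:MVM}, this excludes both conditions defining $s_*$.
\end{proof}

\section{Measure of an observable at the ends of the flow}\label{sec:ends}

\subsection{The observable}
Extend the Boltzmann solution from the shell to $\{|p|\le K\}$ by
\[
\partial_uF_u=(2iq\cdot p-2h\Im\theta)F_u+h\cQ F_u,\qquad F_0=f .
\]
On the shell $F_u=f_{hu}$. Since $\cQ1\le2\Im\theta$, we have $|F_u|\le1$
everywhere. Differentiating the equation in $p$ gives
$\|F_t\|_\Lip\lesssim\tau$. For $E_1,E_2\in I$, set
\[
\zeta=2\eta+i(E_1-E_2),\qquad\tilde F=\int_0^\infty e^{-\zeta u}F_u\,du,\qquad
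w=\cQ\tilde F,
\]
so that
\begin{equation}\label{eq:lap}
(\zeta-2iq\cdot p+2h\Im\theta)\tilde F=f+hw .
\end{equation}
The object we follow is the integral operator $\sT_s$ on $\mathcal K$ with
kernel
\[
\sT_s(E_1,E_2)=R_s^+(E_1)^*\big(f+(1-s)hw\big)R_s^-(E_2).
\]
We also write $w$ for the integral operator with kernel $w$, and put
$X_s=\sS[\sT_s]-w$.

\begin{prop}\label{pro:init}
We have $\|w(E_1,E_2)\|_\infty\lesssim1/|\zeta|$. As operators on
$\mathcal K$, $\|w\|\lesssim1$ and $\|X_0\|\lesssim h$.
\end{prop}
\begin{proof}
Note that $|\zeta|\lesssim h$. The $L^2$ norm of $\tilde F$ on the shell is
$\lesssim1/|\zeta|$. If $\hat G(0)>0$ this is Lemma~\ref{lem:gap} with
$z=\zeta/h$. If $T\le K$ it follows from $|\tilde F|\le1/(2\eta)$. Hence
$\|w\|_\Lip\lesssim1/|\zeta|$. The coefficient in \eqref{eq:lap} has real part
at least $2h\nu\gtrsim h$ and Lipschitz constant $\lesssim h$. So
$\|\tilde F\|_\Lip\lesssim1/|\zeta|$ as well.

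The difference $(R_0^+(E_1)^*)^{-1}-R_0^-(E_2)^{-1}$ is $i$ times that
coefficient. Therefore
\begin{equation}\label{eq:T0}
\sT_0(E_1,E_2)=-i\big(R_0^-(E_2)-R_0^+(E_1)^*\big)\tilde F .
\end{equation}
Lemma~\ref{lem:free} and $\sS_0[g]-\overline{\sS_0[\bar g]}=i\cQ g$ give
$\|X_0(E_1,E_2)\|\lesssim h/|\zeta|$. Schur's test concludes, since
$\int_IdE_1/|\zeta|\lesssim1$.
\end{proof}

\subsection{Return to the time variable}
Take $\chi_0\in C_0^\infty((-1,1);[0,1])$ with $\chi_0(0)=1$, and let
$\chi(E)=\chi_0((E-E_0)/(K\Omega))$. For $\psi,\psi'$ as in
Proposition~\ref{pro:core}, set
\[
\Psi(E)=\frac{e^{\eta t}}{2\pi}e^{-itE}\chi(E)\psi,\qquad
\varphi(u)=\frac1{2\pi}\int\chi(E)e^{-iu(E-E_0)}dE,
\]
and define $\Psi'$ likewise. We have $\eta t\le1$, $\int\varphi=1$,
$\int|\varphi|\le C$ and $\int|u\varphi(u)|du\le C/(K\Omega)$. Writing the
resolvent as a Laplace transform gives
\begin{equation}\label{eq:time}
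\int_IR_s^\pm(E)\Psi(E)\,dE
=i\int_{u\le t}\varphi(u)e^{(\eta-iE_0)u}e^{-i(t-u)H_s^\pm}\psi\,du .
\end{equation}

\begin{prop}\label{pro:ends}
Let $t\ge1/\Omega$. With overwhelming probability,
\[
\big|\langle\Psi,\sT_1\Psi'\rangle-\langle\psi,e^{itH^+}fe^{-itH^-}\psi'\rangle\big|
+\big|\langle\Psi,\sT_0\Psi'\rangle-\langle\psi,f_T\psi'\rangle\big|\le C/K .
\]
\end{prop}
\begin{proof}
For $j=0,1$ we have
$\sT_j=\iint_{t_1,t_2\ge0}e^{-iE_1t_1+iE_2t_2-\eta(t_1+t_2)}\Phi_j\,dt_1dt_2$.
Here $\Phi_1(t_1,t_2)=e^{it_1H^+}fe^{-it_2H^-}$ and, by \eqref{eq:T0},
\[
\Phi_0(t_1,t_2)=\begin{cases}
F_{t_1}e^{-i(t_2-t_1)H_0^-},&t_2\ge t_1,\\
F_{t_2}e^{i(t_1-t_2)(H_0^+)^*},&t_1\ge t_2 .\end{cases}
\]
Hence $\langle\Psi,\sT_j\Psi'\rangle$ equals
\[
\iint_{u_1,u_2\le t}\overline{\varphi(u_1)}\varphi(u_2)\,
e^{\eta(u_1+u_2)+iE_0(u_1-u_2)}
\langle\psi,\Phi_j(t-u_1,t-u_2)\psi'\rangle\,du_1du_2 .
\]
The factor multiplying $\bar\varphi\varphi$ differs from
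$\langle\psi,\Phi_j(t,t)\psi'\rangle$ by $O(K^{-1}+\Omega|u_1|+\Omega|u_2|)$.
For $j=1$ this follows from \eqref{eq:short} and the localization of
$\psi,\psi'$. For $j=0$ it follows from the bounds $|H_0^\pm-E_0|\le C\Omega$
and $|\partial_uF_u|\le C\Omega$, which hold for $||p|^2-E_0|\le\Omega$. Since
also $\int_{u>t}|\varphi|\le C/K$, we get
$\langle\Psi,\sT_j\Psi'\rangle=\langle\psi,\Phi_j(t,t)\psi'\rangle+O(1/K)$.

Finally $\Phi_0(t,t)=F_t$. The functions $F_t$ and $f_T$ agree on the shell,
and their Lipschitz constants are $\lesssim\tau$. For
$||p|^2-E_0|\le\Omega$ they thus differ by $\lesssim h\tau\le h^\delta$.
\end{proof}

\section{Comparison of the original and approximated dynamics}\label{sec:comp}

\begin{prop}\label{pro:comp}
With overwhelming probability,
$|\langle\Psi,(\sT_1-\sT_0)\Psi'\rangle|\lesssim h^{\delta/2}$.
\end{prop}

In this section $R^\pm$ and $Y^\pm$ act on $\mathcal K$ at each energy, and we
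omit the index $s$ on them. By It\^o's formula and \eqref{eq:ito},
\begin{equation}\label{eq:itoT}
\begin{split}
d\sT_s={}&-\lambda\big(R^{+*}d\cV_s\,\sT_s+\sT_s\,d\cV_s\,R^-\big)
+hR^{+*}X_sR^-ds\\
&+h\big(R^{+*}Y^{+*}\sT_s+\sT_sY^-R^-\big)ds .
\end{split}
\end{equation}
Indeed, the cross variation of the two resolvents gives
$hR^{+*}\sS[\sT_s]R^-$, and the derivative of the middle factor gives
$-hR^{+*}wR^-$.

\subsection{Step 1: A priori bounds}
Let $s\le s_*$. Let $\Phi$ be $\Psi$, $\Psi'$, or $g(E)\delta_x$ with
$\|g\|_{L^2(I)}=1$. We claim that
\begin{equation}\label{eq:Tphi}
\|R^\pm\Phi\|_++\|\sT_s\Phi\|_++\|\sT_s^*\Phi\|_+\lesssim n_s^{1/2}.
\end{equation}
The first term is bounded by Lemma~\ref{lem:apriori}(1),(2). The vector
$u=\int_IR^-(E)\Phi(E)dE$ has norm $\lesssim1$, by \eqref{eq:time} or by
Lemma~\ref{lem:apriori}(3). The part of $\sT_s\Phi$ containing $f$ is
$E\mapsto R^+(E)^*fu$, which is bounded by Lemma~\ref{lem:apriori}(2). By
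Lemma~\ref{lem:apriori}(1) and Proposition~\ref{pro:init}, the part containing
$w$ has norm
\[
\lesssim(1-s)h\cdot n_s\lambda^{-1}\cdot\lambda^{-1}\|R^-\Phi\|_+\lesssim n_s^{1/2}.
\]
The adjoint is treated in the same way.

\subsection{Step 2: The gain term}
We prove that, with overwhelming probability,
\begin{equation}\label{eq:X}
\tn{X_s}\lesssim h^\gamma n_s\qquad(s\le1).
\end{equation}
Apply $\sS$ to \eqref{eq:itoT}, and write $X_s=X_0+Z_s^f+Z_s^w+\Delta_s$. Here
$\Delta$ is the drift, and $Z^f,Z^w$ are the martingale parts of the terms
containing $f$ and $w$. Their coefficients are sums of an expression of the
form of Lemma~\ref{lem:var} and of the adjoint of such an expression. In both,
$B_1$ is an adjoint resolvent, so $\mathsf b_1\lesssim n_s^{1/2}$.

For $Z^f$ take $\mathcal I=I$ and $B_2=R^+(E_1)^*fR^-(E_2)$. Integrating first
in $E_1$, with Lemma~\ref{lem:apriori}(2), we get
\[
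\iint\|B_2\delta_x\|_+^2dE_1dE_2
\lesssim n_s\int_I\|R^-(E_2)\delta_x\|^2dE_2\lesssim n_s^2 .
\]
For $B_2^*$ integrate first in $E_2$. Thus $\mathsf b_2\lesssim n_s$, and
Lemma~\ref{lem:mart} gives
\[
\tn{Z_s^f}\lesssim h^\gamma\Big(\int_0^sn_v^3dv\Big)^{1/2}\le h^\gamma n_s .
\]

For $Z^w$ fix $E_1,E_2$, take for $\mathcal I$ a point, and let
$B_2=(1-s)hR^+(E_1)^*wR^-(E_2)$. By Lemma~\ref{lem:apriori}(1) and
Proposition~\ref{pro:init}, $\mathsf b_2\lesssim n_s^{1/2}/|\zeta|$. Hence
$\tn{Z_s^w(E_1,E_2)}\lesssim h^\gamma n_s^{1/2}/|\zeta|$. Schur's test gives
$\tn{Z_s^w}\lesssim h^\gamma n_s^{1/2}$ on $\mathcal K$.

Now work on the event of Proposition~\ref{pro:one}. Test the last line of
\eqref{eq:itoT} between $g\delta_x$ and $g'\delta_y$, with $g,g'$ of norm one.
By \eqref{eq:pair} and \eqref{eq:Tphi} the result is $\lesssim h^\gamma n_s^2$.
By \eqref{eq:S}, the same bound holds for the norm of the image of that line
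under $\sS$.

The remaining drift is $h\sS[R^{+*}X_sR^-]$. Apply the first bound of
Lemma~\ref{lem:apriori}(4) to $\Delta_s$, and the second to
$X_0+Z_s^f+Z_s^w$. Then \eqref{eq:gron} applies to $y_s=\|\Delta_s\|_\nu$,
with $a\lesssim h^\gamma$. This proves \eqref{eq:X}.

\subsection{Step 3: The measurement}
Test \eqref{eq:itoT} between $\Psi$ and $\Psi'$. By \eqref{eq:pair},
\eqref{eq:Tphi}, \eqref{eq:X} and Proposition~\ref{pro:one}, the drift is
$\lesssim h^\gamma n_s^2$. By \eqref{eq:qv} and \eqref{eq:Tphi}, the quadratic
variation grows at a rate $\lesssim h^\gamma n_s^2$. Since
$\int_0^1n_s^2ds\le C\tau$, Lemma~\ref{lem:mart} gives
\[
|\langle\Psi,(\sT_1-\sT_0)\Psi'\rangle|
\lesssim h^\gamma\tau+(h^\gamma\tau)^{1/2}\lesssim h^{\delta/2}.
\]
This proves Proposition~\ref{pro:comp}.

\begin{proof}[Proof of Proposition~\ref{pro:core}]
For $t\ge1/\Omega$, combine Propositions~\ref{pro:ends} and~\ref{pro:comp}.
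For $t\le1/\Omega$, \eqref{eq:short} gives $e^{itH^+}fe^{-itH^-}=f+O(1/K)$,
while $f_T=f+O(T\langle k\rangle)=f+O(K^{-3})$.
\end{proof}

\section{The derivation of the Boltzmann equation}\label{sec:end}

\subsection{The fixed field}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{pro:red} gives \eqref{eq:main} for pure states and
$b=e^{ik\cdot x}f(\xi)$ with $|k|\le K$, the right side being
$CK^{-1}\|f\|_\Lip$. For $|k|>K$ the left side is at most
$2\|f\|_\infty\le2K^{-1}|k|\|f\|_\infty$. Decompose $b$ in plane waves and
$\rho$ in pure states. Minkowski's inequality gives \eqref{eq:main} with
$c=\epsilon$. If $\hat G(0)=0$, take $\delta=\gamma/2$ and $T\le K$. If $h$ is
not small, the estimate is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diff}]
Apply the theorem to $b(x/\sqrt T,\xi)$, whose norm is at most $\|b\|$ for
$T\ge1$. Then use Lemma~\ref{lem:heat} for each $k$, and dominated
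convergence.
\end{proof}

\subsection{Short renewal times}
We now work on $\R^d$, with $H^\pm=|D\pm q/2|^2+\lambda\cV_\omega$ and $q=hk$.

\begin{prop}\label{pro:step}
Fix $k$ and $c_0>0$. Let $f$ be supported in $\mathcal A$ with
$\|f\|_\Lip\le1$. If $t\ge1$ and $\Delta t=ht\le h^{c_0}$, then
\[
\big\|\E[e^{itH^+}f(D)e^{-itH^-}]-f_{\Delta t}(D)\big\|
\le C\Delta t\big(\Delta t^{1/2}\log^2(2t)+t^{-1/2}\big).
\]
\end{prop}
\begin{proof}
Fix a large integer $j_0$. Consider the $j$-th iterated integral of the field
in the interaction picture. Let $x_j(t)$ be the supremum of its norm on
$\{\sN\le j_0-j\}$, over time intervals of length at most $t$. Put
\[
\mathsf e(\alpha)=\int_0^te^{iu\alpha}du,\qquad
\mathsf d(\alpha)=\int_0^t(t-u)e^{-iu\alpha}du,\qquad
\mathsf r(\alpha)=\min\{t,1/|\alpha|\}.
\]
Then $|\mathsf e|\le C\mathsf r$, $|\mathsf e'|\le Ct\mathsf r$,
$|\mathsf d'|\le Ct\mathsf r^2$ and $2\Re\mathsf d=|\mathsf e|^2$. By
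Lemma~\ref{lem:basic}(1),
\begin{equation}\label{eq:r}
\sup_p\int\langle p-p'\rangle\hat G(p-p')\,\mathsf r(|p'|^2-|p|^2)^2dp'\le Ct .
\end{equation}
With \eqref{eq:field} this gives $x_1(t)\le C\sqrt t$ and $x_j(1)\le C$.
Cutting an interval in two gives
$x_j(2t)\le2x_j(t)+\sum_{0<i<j}x_i(t)x_{j-i}(t)$. By induction,
$x_2(t)\le Ct\log2t$, and then $x_j(t)\le C(t\log2t)^{j/2}$ for all
$j\le j_0$.

The remainder of order $j_0$ in the Dyson expansion is at most
$C\lambda^{j_0}t\,x_{j_0-1}(t)$. This is $O(\Delta t^2)$ if $j_0$ is large in
terms of $c_0$. In the product of the two expansions, the terms of total
degree one have mean zero. Those of degree at least three are
$O((\Delta t\log2t)^{3/2})$. The terms of degree zero and two give the
multiplier
\[
g(p)+h\int\hat G(p-p')\Big(g(p')\overline{\mathsf e(\alpha_+)}\mathsf e(\alpha_-)
-g(p)\big(\overline{\mathsf d(\alpha_+)}+\mathsf d(\alpha_-)\big)\Big)
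\frac{dp'}{(2\pi)^d},
\]
where $g=e^{2i\Delta t\,k\cdot p}f$ and
$\alpha_\pm=|p'\pm q/2|^2-|p\pm q/2|^2$.

Replace $q$ by $0$ in $\alpha_\pm$. By the bounds on $\mathsf e'$ and
$\mathsf d'$, and \eqref{eq:r} at the intermediate points, this costs
$O(h|q|t^2)=O(\Delta t^2)$. Up to $O(\Delta t^2)$, the multiplier is therefore
$f+\Delta t\,(2ik\cdot p+Q^{(t)})f$, where
\[
Q^{(t)}f(p)=\int_0^\infty\frac{|\mathsf e(e-|p|^2)|^2}{2\pi t}
\big(\cQ_ef(p)-f(p)\cQ_e1(p)\big)de .
\]
The bracket, extended by zero to $e\le0$, is bounded. It differs from $Qf(p)$
by $O(|e-|p|^2|)$, uniformly in $p$, because $f$ is Lipschitz and supported in
$\mathcal A$. The first factor is the Fej\'er kernel. Hence
$Q^{(t)}f=Qf+O(t^{-1/2})$. Finally
$f_{\Delta t}=f+\Delta t\,(2ik\cdot p+Q)f+O(\Delta t^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:renewal}]
Choose $\mathcal A$ containing the momenta in the support of $b$, and let $c$
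be as in the second part of Theorem~\ref{thm:main}. By
Lemma~\ref{lem:basic}, $\|b_S\|$ is bounded for $S\le T$.

If $\Delta t\ge h^{c/2}$, apply \eqref{eq:main} to the symbols
$b_{j\Delta t}$ and the states $\rho^h_{N-j-1,\Delta t}$, and sum over
$0\le j<N$. The total error is $O(Nh^c)=O(h^{c/2})$.

If $\Delta t\le h^{c/2}$, fix $k$. The map
$B\mapsto\E[e^{itH^+}Be^{-itH^-}]$ is a contraction. Apply
Proposition~\ref{pro:step} to the functions $f_{j\Delta t}$ and sum over $j$.
The error for the plane wave $e^{ik\cdot x}f(\xi)$ is
$O(h^{c/4}\log^2(1/h)+(h/\Delta t)^{1/2})$, which tends to zero. It is also at
most $2\|f\|_\infty$, so dominated convergence in $k$ proves the first claim.

The symbol $b_T$ is smooth and compactly supported in $\{\xi\ne0\}$; see
\cite[Section~3]{Br}. So every semiclassical measure of the final states
coincides with $\mu_T$ on $\{\xi\ne0\}$. It has mass at most one, and $\mu_T$
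has mass one there. Hence it equals $\mu_T$.
\end{proof}

\begin{rem}\label{rem:sharp}
Suppose that $t=\Delta t/h$ is constant, and take $k=0$. For every bounded
$f$, the expansion above shows that one step maps $f$ to
$f+\Delta t\,Q^{(t)}f+O(h^{3/2}\|f\|_\infty)$. The operator $Q^{(t)}$ is
bounded on $L^\infty$, so $N$ steps converge to $e^{TQ^{(t)}}f$. If $V\neq0$,
this evolution does not conserve the kinetic energy. The Boltzmann limit
therefore fails at $\alpha=1$.
\end{rem}

\end{document}
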